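# The trivial zero conjecture for GL(2n) and for odd symmetric powers of elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Greenberg's trivial zero formula for the cyclotomic $p$-adic $L$-function of an ordinary cuspidal representation of $\mathrm{GL}_{2n}$ of symplectic type over a totally real field. The prime $p$, the tame level and the number of trivial zeros are arbitrary, and there is no hypothesis on the residual representation. In particular, the Mazur–Tate–Teitelbaum formula holds for all odd symmetric powers of an elliptic curve. The main tool is the Cartesian-square lemma behind Euler system norm relations, extended from the open orbit to two of its boundary divisors.

## 1. Results

Fix a prime $p$, an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$, a totally real field $F$ of degree $d$, and a nontrivial character $\psi$ of $\mathbb A_F/F$. Let $E/\mathbb Q_p$ be a large finite extension with integers $O$. Put $G=\mathrm{GL}_{2n}$, with upper and lower Borel subgroups $B=TN$ and $\bar B=T\bar N$. Write $i'=2n+1-i$.

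Reciprocity sends uniformizers to geometric Frobenius elements. For $v\mid p$, fix a uniformizer $\varpi_v$ and put $\ell_v=\log_p\circ N_{F_v/\mathbb Q_p}$, with $\log_pp=0$.

Let $\pi$ be a unitary cuspidal representation of $G(\mathbb A_F)$ satisfying:

* **(H1)** $\pi$ is cohomological for the algebraic representation $V_\lambda$, where $\lambda_{\sigma,i'}=-\lambda_{\sigma,i}$. Thus the centre $1/2$ is critical.
* **(H2)** $\pi$ has a Shalika model for a totally even character $\eta$ of finite order. In particular $\pi\cong\pi^\vee\otimes\eta$.
* **(H3)** $\pi$ is ordinary at each $v\mid p$. That is, $\pi_v$ is a quotient of the unnormalized induction $\mathrm{Ind}_{\bar B}^Ga_v$, where $a_v=\mu_v\delta_B^{-1/2}$ is unramified and $\alpha_v:=\lambda_va_v$ takes unit values.

Here $\lambda_v$ is the algebraic character of $T(F_v)$ defined by $\lambda$. Condition (H3) is equivalent to the existence of an Iwahori-fixed eigenvector with unit normalized $U$-eigenvalues. Subscripts $i$ denote the coordinates of a character of $T$.

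Let $V$ be the Galois representation with $L(V,s)=L(s+\frac12,\pi)$. At $v\mid p$ it is upper triangular, with diagonal characters $\xi_{v,i}=\alpha_{v,i}\,\mathrm{cyc}^{n+1-i}$. Put
$$S=\{v\mid p:\ \alpha_{v,n}=1\},\qquad r=|S|.$$
For $v\in S$, the middle two-dimensional subquotient is an extension of $E$ by $E(1)$. Its Kummer class $\mathbf q_v$ has nonzero valuation (§2). The Fontaine–Mazur invariant is
$$\mathcal L_v=\ell_v(\mathbf q_v)/\mathrm{ord}_v(\mathbf q_v).$$

The Coates–Perrin-Riou factor at $v$ is
$$\mathcal E_v(\chi)=\prod_{i=1}^n\gamma(\tfrac12,\mu_{v,i}\chi_v,\psi_v)^{-1}.$$
It vanishes at $\chi=1$ exactly when $v\in S$. Define $\mathcal E_v^*=\mathcal E_v(1)$ for $v\notin S$. For $v\in S$, define
$$\mathcal E_v^*=\lim_{\chi\to1}\frac{\mathcal E_v(\chi)}{1-\chi(\varpi_v)^{-1}}\qquad(\chi\text{ unramified}).$$
All $\mathcal E_v^*$ are finite and nonzero.

For a $p$-power root of unity $\zeta$, put $\chi_\zeta=\zeta^{\log_p(\mathrm{cyc})/2p}$. There are a period $\Omega\in\mathbb C^\times$ and an element $\mathscr L\in O[[X]][1/p]$ such that, for all $\zeta$,
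$$\mathscr L(\zeta-1)=\prod_{v\mid p}\mathcal E_v(\chi_\zeta)\cdot\frac{L^{(p)}(\frac12,\pi\otimes\chi_\zeta)}{\Omega}.\tag{1}$$
Here $L^{(p)}$ omits the factors at $p$ and $\infty$. Existence is known ([LS]; see also [AG, DJR]) and is reproved in §5. Given $\Omega$, formula (1) determines $\mathscr L$. Put $L_p(\pi,s)=\mathscr L(e^{2ps}-1)$.

**Theorem A.** *Under (H1)–(H3),*
$$L_p(\pi,s)=\prod_{v\in S}\mathcal L_v\cdot\prod_{v\mid p}\mathcal E_v^*\cdot\frac{L^{(p)}(\frac12,\pi)}{\Omega}\cdot s^r+O(s^{r+1}).$$

The statement does not depend on the normalization of $\Omega$.

**Corollary B.** *Let $A/F$ be a modular elliptic curve with good ordinary or multiplicative reduction at every $v\mid p$, and with split multiplicative reduction at some $v\mid p$. For every $n\ge1$, Theorem A applies to $\mathrm{Sym}^{2n-1}A$. The set $S$ consists of the split multiplicative places above $p$, and $\mathcal L_v$ is the invariant of the Tate period of $A$. For $F=\mathbb Q$ and the standard $\psi$,*
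$$L_p'(\mathrm{Sym}^{2n-1}A,0)=(-1)^{n-1}p^{n(n-1)/2}\,\frac{\log_pq_A}{\mathrm{ord}_p\,q_A}\,\frac{L(\mathrm{Sym}^{2n-1}A,n)}{\Omega}.$$
*In this case the trivial zero is simple if and only if $L(\mathrm{Sym}^{2n-1}A,n)\ne0$.*

### Previous results and what is new

The formula was conjectured by Mazur–Tate–Teitelbaum [MTT] for $n=1$ and by Greenberg [Gr] for ordinary motives. For $\mathrm{GL}_N/\mathbb Q$ and $\pi_p$ Steinberg, it is stated in the above form in [BGW1, Conj. 1.1.4].

* For $n=1$ it is due to Greenberg–Stevens [GS]. Over totally real fields it is due to Mok [Mo], Spieß [Sp] and Barrera–Dimitrov–Jorza [BDJ].
* Rosso [Ro] and Liu–Rosso [LR] treat essentially self-dual representations of odd dimension, under ramification hypotheses.
* Hsieh–Yamana [HY] treat triple products of elliptic curves.
* Barrera Salazar–Graham–Williams [BGW1] treat $\mathrm{GL}_3$. In [BGW2] they compare automorphic and Galois $\mathcal L$-invariants for $\mathrm{GL}_N$, assuming the non-abelian Leopoldt conjecture and further hypotheses.

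For symplectic type with $n\ge2$, [BGW1, §1.1] records that the formula was not known in any case, and I know of no later proof. **Theorem A and Corollary B are new for every $n\ge2$.** We do not prove that $\mathcal L_v\neq 0$ in general, and we do not determine the order of vanishing when the displayed coefficient is zero.

### Method

Cauchi and Rodrigues Jacinto [CRJ], following Loeffler–Skinner–Zerbes, prove norm relations for $\mathrm{GSp}_6$ by translating a subgroup cycle until its square with the $U_p$-correspondence becomes Cartesian. Loeffler [Lo] explained this by an open orbit on a flag variety.

We apply the idea to $\mathrm{GL}_n\times\mathrm{GL}_n\subset\mathrm{GL}_{2n}$, but place the cycle on a boundary divisor of the open orbit. The square then has two components, which produce exactly the vanishing Euler factor. There are two such divisors, so each $v\in S$ has two "improved" $p$-adic $L$-functions in the sense of [GS]. Together they determine the leading term.

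The use of top-degree cohomology follows [HT, BDW]. The Taylor expansion in §7 is a variant of the strategy of [BDJ].

## 2. Galois representations and exceptional places

We use the following theorem ([BLGGT, Thm. 2.1.1 and §2.1], [Ge]).

**(Gal)** *Let $\Pi$ be cuspidal, satisfy (H1) and (H3), and satisfy $\Pi\cong\Pi^\vee\otimes\eta$. There is a semisimple representation $V_\Pi$ of $G_F$ whose Frobenius-semisimplified Weil–Deligne representation at each finite place $v$, including monodromy, is $\mathrm{rec}(\Pi_v\otimes|\det|^{1/2})$. For $v\mid p$ it is semistable and upper triangular, with diagonal $\xi_{v,1},\dots,\xi_{v,2n}$.*

Fix $v\mid p$ and drop it from the notation. By (H3),
$$\mu_i(\varpi)=(\text{unit})\cdot\lambda_i(\varpi)^{-1}|\varpi|^{n+\frac12-i}.$$
So the $p$-adic valuations of the $\mu_i(\varpi)$ increase strictly with $i$, and change sign under $i\mapsto i'$. Since $\pi_v\cong\pi_v^\vee\otimes\eta_v$, the character $\eta_v$ is unramified and
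$$\mu_i\mu_j=\eta_v\iff j=i'.\tag{2}$$
The same valuations show that, for $i\le n$, we never have $\mu_i=|\cdot|^{-1/2}$, and that $\mu_i=|\cdot|^{1/2}$ exactly when $i=n$ and $v\in S$. This proves the assertions about $\mathcal E_v$ and $\mathcal E_v^*$ in §1.

Let $v\in S$. Then $\lambda_n=1$ as a character of $F_v^\times$, and $\mu_n=|\cdot|^{1/2}$. By unitarity, $|\cdot|^{-1/2}$ is one of the $\mu_j$, and its valuation forces $j=n+1$. Hence $\eta_v=1$, $\xi_n=\mathrm{cyc}$ and $\xi_{n+1}=1$.

The $\mu_i$ are distinct and $\pi_v$ is generic, so $\mu_n$ and $\mu_{n+1}$ lie in the same segment. By (Gal), monodromy is nonzero on the middle subquotient. Therefore $\mathrm{ord}_v(\mathbf q_v)\ne0$.

## 3. The Cartesian lemma and its boundary version

Let $J\in G(\mathbb Q)$ exchange the basis vectors $\mathbf e_i$ and $\mathbf e_{i'}$ for $i<n$, fix $\mathbf e_n$, and negate $\mathbf e_{n+1}$. Its eigenspaces $W^\pm$ have dimension $n$. Its centralizer is $H=\mathrm{GL}(W^+)\times\mathrm{GL}(W^-)$, whose elements we write as $h=(h^+,h^-)$.

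Let $P\supset B$ be the parabolic with Levi subgroup $\mathrm{GL}_1^{n-1}\times\mathrm{GL}_2\times\mathrm{GL}_1^{n-1}$. In the middle $\mathrm{GL}_2$, put
$$u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Since $JPJ=\bar P$, we have
$$H\cap\bar P=T_H:=\{t\in T:\ t_i=t_{i'}\text{ for }i<n\}.$$

In §§3–4 we fix $v\mid p$, and groups denote their $F_v$-points. Let $T_0=T(O_v)$. Let $T_\varpi$ be the group of diagonal matrices with entries in $\varpi^{\mathbb Z}$, and $T^+\subset T_\varpi$ the monoid with non-increasing exponents.

Let $I$ be the conjugate of the standard Iwahori subgroup by
$$z=\mathrm{diag}(\varpi^{c(n-1)},\dots,\varpi^c,1,1,\varpi^{-c},\dots,\varpi^{-c(n-1)}).$$
Put $H_g=H\cap gIg^{-1}$, $\mathcal C_0=I\bar N$ and $\mathcal C=I\bar B$.

**Lemma 3.1.** *For $c$ large, the following hold for $H$, and likewise for $wHw$.*

1. $\mathcal C_0=H_1\,u(O_v)\,T_0\bar N$.
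2. *If $h\in H$ and both $x$ and $hx$ lie in $\mathcal C_0$, then $h\in H_1$.*

*Proof.* For $Y\in\mathrm{Lie}\,N_P$ we have $Y=(Y+JYJ)-JYJ$. So $\mathrm{Lie}\,H+\mathrm{Lie}\,\bar P=\mathrm{Lie}\,G$, and $H\cdot(\bar P\cap I_{\rm std})$ contains a neighbourhood of $1$. For large $c$, this neighbourhood contains $N_P\cap I$. Also $\bar P\cap I\supset\bar P\cap I_{\rm std}$. Hence
$$I=(N_P\cap I)(\bar P\cap I)=H_1(\bar P\cap I),$$
which gives (1).

Suppose $hu(y)\bar b=u(y')\bar b'$ with $h\in H$ and $\bar b,\bar b'\in T_0\bar N$. Then $h\in H\cap\bar P=T_H$. Uniqueness of coordinates on the big cell gives
$$h\in T_H\cap T_0,\qquad y'=(h_n/h_{n+1})\,y,\qquad\bar b'=h\bar b.\tag{3}$$
Together with (1), this proves (2). The proof for $wHw$ is identical. ∎

Fix such a $c$. Each $x\in\mathcal C$ can be written $hu(y)\bar b$ with $h\in H_1$, $y\in O_v$, $\bar b\in\bar B$. By (3), $|y|$ depends only on $x$.

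For $t\in T^+$ we have $ItI\subset\mathcal C_0t$. The sets $\delta\mathcal C$, for $\delta\in ItI/I$, partition $\mathcal C$. We call them *$t$-cells*.

### Symbols

Let $R$ be a profinite $O$-algebra, or $\mathbb C$ with the discrete topology. Take continuous characters $\chi:F_v^\times\to R^\times$ and $\kappa:T_0\to R^\times$ with $\kappa_{i'}=\kappa_i^{-1}$. Extend $\kappa$ to $\bar B$, trivially on $T_\varpi\bar N$. Put
$$\tilde\chi(h)=\chi(\det h^+/\det h^-)\,\eta(\det h^-)^{-1}.$$

Let $\mathscr A$ be the module of continuous $f:\mathcal C\to R$ with $f(x\bar b)=\kappa(\bar b)^{-1}f(x)$. The monoid $IT^+I$ acts on it by $(f|\delta)(x)=f(\delta x)$.

A *symbol* is a function $\phi:G\to\mathscr A$, supported on finitely many double cosets $HgI$, such that
$$\phi(hgk)=\tilde\chi(h)\,\phi(g)|k\qquad(h\in H,\ k\in I).$$
Hecke operators act on symbols by
$$(\phi U_t)(g)=\sum_{\delta\in I\backslash ItI}\phi(g\delta^{-1})|\delta.$$

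Let $\omega:O_v\to R$ be continuous, with $\omega(by)=(\chi\kappa_n)(b)\,\omega(y)$ for $b\in O_v^\times$. By (3), the formula
$$f_\omega(hu(y)\bar b)=\tilde\chi(h)\,\omega(y)\,\kappa(\bar b)^{-1}\qquad(h\in H_1)$$
is well defined. It is continuous because $H_1\times O_v\times(\bar B\cap I)\to I$ is a surjection of compact Hausdorff spaces. Let $\phi_\omega$ be the symbol supported on $HI$ with $\phi_\omega(1)=f_\omega$.

**Lemma 3.2 (Cartesian lemma).** *The symbol $\phi_\omega U_t$ is supported on $HItI$, and*
$$(\phi_\omega U_t)(h\delta)=\tilde\chi(h)\,f_\omega|\delta\qquad(h\in H,\ \delta\in ItI).$$

*Proof.* Suppose $h\delta=h'\delta'$ with $\delta,\delta'\in ItI\subset\mathcal C_0t$. Lemma 3.1(2) gives $h'^{-1}h\in H_1$, so $I\delta=I\delta'$. Thus only one term of the defining sum can be nonzero. ∎

We use three symbols.

* $\phi^0=\phi_\omega$ for $\omega=(\chi\kappa_n)1_{O_v^\times}$. This is always defined.
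* $\phi^+=\phi_\omega$ for $\omega=1_{O_v}$. This is defined when $\chi\kappa_n$ is trivial on $O_v^\times$.
* $\phi^-(g)=\phi^{+,w}(wg)$, where $\phi^{+,w}$ is the symbol $\phi^+$ for the group $wHw$ and the character $h\mapsto\tilde\chi(whw)$. This is defined when $\chi^{-1}\kappa_n$ is trivial on $O_v^\times$.

Put $\tau=\mathrm{diag}(\varpi1_n,1_n)$ and $\tau'=\mathrm{diag}(\varpi1_{n-1},1_{n+1})$.

**Proposition 3.3.**

1. *Let $t\in\tau T^+$. Then $\phi^0U_t$ is supported on $Hu(1)tI$, and $H_{u(1)t}$ is transitive on $u(1)t\mathcal C/\bar B$. Any symbol $\phi$ supported on this double coset is determined by $\phi(u(1)t)(1)$. For $\phi^0U_t$ this value is $1$.*
2. *Suppose $\eta_v=1$ and $\kappa_n(-1)=1$. For $\epsilon=\pm1$, whenever $\phi^\epsilon$ is defined,*
$$\phi^0U_\tau=\phi^\epsilon\big(U_\tau-\chi(\varpi)^{-\epsilon}U_{\tau'}\big).\tag{4}$$

*Proof.* A $t$-cell containing $hu(y)$, with $h\in H_1$, equals $hu(y)t\mathcal C$. It follows that:

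* every $\tau'$-cell is an $H_1$-translate of $\tau'\mathcal C$;
* a $\tau$-cell containing a point with $|y|<1$ is an $H_1$-translate of $\tau\mathcal C$;
* a $t$-cell containing a point with $|y|=1$ is an $H_1$-translate of $u(1)t\mathcal C$.

Put $\gamma=\tau\tau'^{-1}\in T_H$. For $x\in\mathcal C_0$, write $\tau'x\tau'^{-1}=hu(y)\bar b$ as in Lemma 3.1(1). Then
$$\tau x\tau^{-1}=(\gamma h\gamma^{-1})\,u(\varpi y)\,(\gamma\bar b\gamma^{-1})\in\mathcal C_0.\tag{5}$$
By Lemma 3.1(2), $\gamma h\gamma^{-1}\in H_1$. So $|y|<1$ throughout $\tau\mathcal C$. By the second bullet, $|y|=1$ throughout $u(1)\tau\mathcal C$.

(1) The support statement follows from Lemma 3.2 and the third bullet. The cell $u(1)t\mathcal C\subset u(1)\tau\mathcal C$ lies in $H_1u(1)\bar B$. An element of $H_1$ moving $u(1)$ into this cell preserves the cell, so it lies in $H_{u(1)t}$. This gives transitivity, and hence the uniqueness statement. The last value comes from Lemma 3.2.

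(2) Let $\epsilon=+1$. Write $\phi^+=\phi^0+\phi^<$, where $\phi^<$ corresponds to $\omega=1_{\varpi O_v}$. By Lemma 3.2, both $\phi^<U_\tau$ and $\phi^+U_{\tau'}$ are supported on $H\tau I=H\tau'I$. With $f^+=\phi^+(1)$, their values at $\tau=\gamma\tau'$ are $f^+|\tau$ and $\chi(\varpi)f^+|\tau'$ respectively. By (5), $f^+|\tau=f^+|\tau'$. Therefore $\phi^<U_\tau=\chi(\varpi)^{-1}\phi^+U_{\tau'}$, which is (4).

For $\epsilon=-1$, apply the same argument to $wHw$, noting that $\tilde\chi(w\gamma w)=\chi(\varpi)^{-1}$. The right side of (4) is then supported on $Hwu(1)\tau I$. Its value at $wu(1)\tau$, evaluated at $x=1$, is $1$. Now
$$wu(1)\tau=u(1)\tau k,\qquad k=\begin{pmatrix}-1&0\\ \varpi&1\end{pmatrix}\in I\cap\bar B,\qquad\kappa(k)=\kappa_n(-1)=1.$$
So the left side has the same support and the same value. Part (1) finishes the proof. ∎

## 4. The local zeta integrals

Take $R=\mathbb C$ and $\kappa=1$. Call a symbol *scalar* if its values are constant functions. When $\tilde\chi$ is trivial on $H_g$, let $[g]$ be the scalar symbol supported on $HgI$ with value $1$ at $g$.

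Call $t\in\tau T^+$ *deep* for $\chi$ if $\tilde\chi$ is trivial on $H_{u(1)t}$. In that case $\phi^0U_t=[u(1)t]$. If $\chi$ is unramified, every $t\in\tau T^+$ is deep, $\phi^+=[1]$, and $\phi^-=[w]$.

Realize $\mathrm{Ind}_{\bar B}^Ga$ on functions with $f(x\bar b)=a(\bar b)^{-1}f(x)$, with $G$ acting by left translation. Let $\mathbf f$ be supported on $\mathcal C$ and equal to $1$ on $I$. Then $U_t\mathbf f=a(t)\mathbf f$.

The subspace $u(1)\langle\mathbf e_{n+1},\dots,\mathbf e_{2n}\rangle$ is the graph of an isomorphism $W^-\to W^+$. Choose rational bases of $W^\pm$ in which this isomorphism is the identity. Block matrices below refer to these bases.

Let $\mathrm{Sh}$ be the Shalika functional of $\pi_v$ for $(\eta,\psi^{-1})$, pulled back to the induced representation. Define, by meromorphic continuation in $\chi$,
$$\mathcal Z_\chi(f)=\int_{\mathrm{GL}_n(F_v)}\mathrm{Sh}\big(\mathrm{diag}(g,1)f\big)\,\chi(\det g)\,d^\times g.$$
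This functional transforms under $H$ by $\tilde\chi^{-1}$. By Friedberg–Jacquet [FJ, §3], it is a holomorphic multiple of $L(\frac12,\pi_v\otimes\chi)$, and for a suitable $f$ it equals this $L$-factor for all unramified $\chi$. In particular it is regular at unitary $\chi$.

For scalar $\phi$, put
$$\langle\phi\rangle_\chi=\sum_{g\in H\backslash G/I}\mathrm{vol}(H_g)^{-1}\phi(g)\,\mathcal Z_\chi(g\mathbf f).$$
This is an integral over $H\backslash G$, so $\langle\phi U_t\rangle_\chi=a(t)\langle\phi\rangle_\chi$.

**Proposition 4.1.** *All sufficiently dominant $t$ are deep for a given $\chi$. There is $c_v\ne0$, independent of $\chi$, such that for deep $t$*
$$a(t)^{-1}\big\langle[u(1)t]\big\rangle_\chi=c_v\,\mathcal E_v(\chi).$$
*If $v\in S$, then $\langle[1]\rangle_1=c_v\mathcal E_v^*$ and $\langle[w]\rangle_1=-c_v\mathcal E_v^*$.*

*Proof.* **Step 1: dependence on $\chi$.** Induce in stages from $\sigma_1\otimes\sigma_2$, where $\sigma_1$ is the principal series of $\mu_1,\dots,\mu_n$. A vector supported in the Siegel big cell is a compactly supported function $f(Z)$ of $Z\in M_n(F_v)$, with values in $\sigma_1\otimes\sigma_2$. On such vectors, equivariance forces
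$$\mathrm{Sh}(f)=\beta\Big(\int f(Z)\,\psi^{-1}(\mathrm{tr}\,Z)\,dZ\Big),$$
where $\beta$ transforms under the diagonal $\mathrm{GL}_n$ by $\eta\circ\det$. Put $\hat f(g)=\int f(Z)\psi^{-1}(\mathrm{tr}\,gZ)\,dZ$. Then
$$\mathcal Z_\chi(f)=\int\beta\big(\sigma_1(g)\hat f(g)\big)\,\chi(\det g)\,|\det g|^{n/2}\,d^\times g.$$
This is a finite sum of Godement–Jacquet integrals for $\sigma_1$.

On the open orbit $\mathcal O=Hu(1)\bar B$, the coordinate $Z$ is given by $Z(hu(1)\bar b)=h^+(h^-)^{-1}$. For $f$ supported in $\mathcal O$, the local functional equation [GJ, §3] gives
$$\mathcal Z_\chi(f)=\mathcal E_v(\chi)\,\mathcal J\big(\chi(\det Z)^{-1}f\big),\tag{6}$$
where
$$\mathcal J(f)=\int\beta\big(\sigma_1(Z)^{-1}f(Z)\big)\,|\det Z|^{n/2}\,d^\times Z$$
does not depend on $\chi$.

By Proposition 3.3(1), $t$ is deep exactly when $\chi(\det Z)=1$ on $u(1)t\mathcal C$. These cells shrink to the point $u(1)\bar B$, which proves the first assertion.

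The vector $u(1)t\mathbf f$ is supported on this cell. So (6) gives the desired formula with a constant that is independent of $\chi$, but might depend on $t$. It does not depend on $t$: take $\chi$ unramified and use $[u(1)\tau]U_{t'}=[u(1)\tau t']$.

**Step 2: $c_v\neq0$.** By (6), $\mathcal J$ transforms under $H$ by $\eta(\det h^-)$. It is therefore a multiple of the equivariant integral over the homogeneous space $\mathcal O/\bar B$. That integral is nonzero on $u(1)\tau\mathbf f$, which is invariant under $H_{u(1)\tau}$ and supported on one orbit of this group. So $c_v=0$ would force every $\mathcal Z_\chi$ to vanish on all vectors supported in $\mathcal O$.

Take $\chi$ unramified and generic, so that $\mathcal Z_\chi\ne0$. Filter the induced representation by the finitely many $H$-orbits on $G/\bar B$. It suffices to show that only $\mathcal O$ can carry a $\tilde\chi^{-1}$-equivariant functional.

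By [HW], each orbit has a representative $x$ such that $J_x=x^{-1}Jx$ normalizes $T$. Let $\theta$ be the induced involution of $\{1,\dots,2n\}$, and put $H^x=x^{-1}Hx$. By Frobenius reciprocity, the orbit carries a functional only if
$$\mu(t)\,\delta_{\bar B}^{1/2}(t)\,\delta_{\bar B\cap H^x}^{-1}(t)\,\tilde\chi(xtx^{-1})=1\qquad(t\in T\cap H^x).$$

If $\theta$ fixes some $i$, this fails on the $i$-th coordinate torus for generic $\chi$.

Otherwise $\theta$ fixes no root. The negative roots $\rho$ with $\theta\rho<0$ then form pairs $\{\rho,\theta\rho\}$, and each pair contributes one line to $\mathrm{Lie}(\bar B\cap H^x)$. The remaining negative roots are permuted by $\rho\mapsto-\theta\rho$, so their product has absolute value $1$ on $T\cap H^x$. Thus the modulus characters cancel, and the condition becomes $\mu_i\mu_{\theta(i)}=\eta_v$ for all $i$.

By (2), $J_x$ is antidiagonal. All antidiagonal involutions are $T$-conjugate, and $u(1)^{-1}Ju(1)$ is $\bar B$-conjugate to one of them. So the orbit is $\mathcal O$.

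**Step 3.** For $v\in S$ we have $a(\tau)=a(\tau')$. For unramified $\chi$, relation (4) gives
$$c_v\mathcal E_v(\chi)=\big(1-\chi(\varpi)^{-\epsilon}\big)\langle\phi^\epsilon\rangle_\chi.$$
Let $\chi\to1$. ∎

In particular, $\mathbf f$ has nonzero image $\mathbf f_v$ in $\pi_v$. It spans the generalized $a$-eigenspace of $\pi_v^I$, because the $\mu_i$ are distinct.

## 5. Modular symbols in families

### 5.1 Ordinary cohomology

At each $v$ not dividing $p\infty$, choose a Friedberg–Jacquet test vector as in §4, spherical for almost all $v$. Let $K^p$ be a principal congruence subgroup that fixes these vectors and the newvector, satisfies $\eta(\det K^p)=1$, and is neat modulo the centre. Let $I$ now be the product of the Iwahori subgroups of §3. Put
$$Y=G(F)\backslash G(\mathbb A_F)/K^pIK_\infty^\circ,\qquad i_0=d(n^2+n-1).$$
Here $K_\infty$ is the product of the centre and a maximal compact subgroup normalized by $J$.

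Let $\Lambda=O[[X_v:v\mid p]]$, and write $1+X_v=e^{2pk_v}$ and $1+X=e^{2ps}$. Define a weight with values in $\Lambda^\times$ by
$$\kappa_{v,i}(y)=\lambda_{v,i}(y)\,e^{(2n+1-2i)k_v\ell_v(y)}\qquad(y\in O_v^\times).$$
Define the idele class character $\chi=(1+X)^{\log_p(\mathrm{cyc})/2p}$, so that $\chi_v=e^{s\ell_v}$ for $v\mid p$.

Call $k=(k_v)$ *classical* if $k=0$ or if every $k_v$ is a positive multiple of $2(p-1)$. At such a point, $\kappa$ specializes to a self-dual dominant weight $\lambda_k$, which is regular if $k\neq 0$.

Let $\mathscr D$ be the $\Lambda$-dual of $\mathscr A$, formed over all $v\mid p$. It is the module of $\Lambda$-valued measures on $N\cap I$. The centre of $I$ acts trivially on it, so it defines a local system on $Y$.

Realize $V_{\lambda_k}$ as the algebraic functions with $\Theta(g\bar b)=\lambda_k(\bar b)^{-1}\Theta(g)$. Restriction to $\mathcal C_0$ gives, by duality, a specialization map $\mathscr D\to V_{\lambda_k}^\vee$. Under it, $U_t$ becomes $\lambda_k(t)$ times the classical operator.

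Let $\mathbf H_c^j$ and $\mathbf H_\partial^j$ be the ordinary parts of the compactly supported and boundary cohomology of $\mathscr D$. We use Hida's control theorem in the following form (see [Hi, AS, KT]).

**(Con)** *For $?\in\{c,\partial\}$, the $\Lambda$-modules $\mathbf H^j_?$ are finitely generated. At each classical $k$ there is a Hecke-equivariant spectral sequence*
$$\mathrm{Tor}^\Lambda_{-i}(\mathbf H_?^j,E_k)\Rightarrow H_?^{i+j}(Y,V_{\lambda_k}^\vee)^{\rm ord}.$$

We recall why this holds. The module $\mathscr D$ is $\Lambda$-flat, and the cohomology is computed by finite complexes. A strictly dominant $t$ contracts $\mathcal C/\bar B$ to a point. So $U_t$ is topologically nilpotent with coefficients in the weight $\lambda_k$ measures that kill $V_{\lambda_k}$. Topological Nakayama and the Koszul resolution then give (Con).

Let $\mathbb T$ be the finite $\Lambda$-algebra generated on these modules by the good spherical Hecke operators and the $U_t$. By (Con) and Nakayama's lemma, an eigensystem over a classical $k$ lies in the support of $\mathbf H_?^*$ exactly when it occurs in classical cohomology. The top degrees in which it occurs agree, and specialization is an isomorphism in that degree.

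Let $\theta_0$ be the eigensystem of $\pi$, with $\theta_0(U_t)=\alpha(t)$. By Franke–Schwermer [FS], the Jacquet–Shalika classification theorem and Poincaré duality, $\theta_0$ does not occur in boundary cohomology, and its generalized eigenspace in $H_c^*$ is cuspidal. The top cuspidal degree is $i_0$. In that degree, each sign character $\varepsilon$ of $K_\infty/K_\infty^\circ$ contributes exactly one copy of
$$(\pi_f^p)^{K^p}\otimes\bigotimes_{v\mid p}\mathbf f_v\tag{7}$$
(see [GR]).

### 5.2 Evaluation maps

For $g\in G(F\otimes\mathbb Q_p)$, put
$$Y_g=H(F)\backslash H(\mathbb A_F)/(H\cap K^p)H_g(H\cap K_\infty)^\circ.$$
This is an oriented manifold of dimension $i_0$, and the map $h\mapsto hg$ to $Y$ is proper [DJR, §2.1].

Let $\phi$ be a product of local symbols over a profinite $\Lambda[[X]]$-algebra $R$. Write sections of $\mathscr D$ as functions with $\Phi(gk)=k^{-1}\Phi(g)$. Then
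$$\Phi\mapsto\tilde\chi(h)\,\langle\Phi(hg),\phi(g)\rangle$$
is a map from the pullback of $\mathscr D$ to the constant sheaf $R$ on $Y_g$. Integrating, and summing over $g\in H\backslash G/I$, gives a $\Lambda$-linear map
$$\mathrm{Ev}(\phi,-):\mathbf H_c^{i_0}\to R.$$
It satisfies
$$\mathrm{Ev}(\phi,U_t\Phi)=\mathrm{Ev}(\phi U_t,\Phi).\tag{8}$$
Indeed, integration is compatible with traces along finite covers. So both sides equal a sum over the $H$-orbits of pairs $(gI,g'I)$ with $\delta=g^{-1}g'\in ItI$. Each term is the integral of $\tilde\chi(h)\langle\Phi(hg'),\phi(g)|\delta\rangle$ at level $H_g\cap H_{g'}$. The covering degrees are the group indices, since all these levels have the same intersection with the centre.

The representation $V_\lambda$ contains an $H$-invariant vector $\Theta=\prod_{v\mid p}\Theta_v$ [GR, §6]. Since $\mathcal O$ is Zariski dense, we can normalize $\Theta_v(u(1))=1$. A scalar symbol $\phi$ gives a symbol of weight $\lambda$, namely
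$$(\phi\Theta)(g)(x)=\phi(g)\,\Theta(gx)\qquad(x\in\mathcal C_0).$$

Let $\Phi_0$ be the class in (7) given by the chosen tame test vectors. We use the cohomological form of the Friedberg–Jacquet integral [FJ, GR, DJR].

**(FJ)** *For a suitable sign $\varepsilon$, there is $C\ne0$ such that, for all $\chi=\chi_\zeta$ and all scalar $\phi=\otimes\phi_v$,*
$$\mathrm{Ev}(\phi\Theta,\Phi_0)=C\,L^{(p)}(\tfrac12,\pi\otimes\chi)\prod_{v\mid p}\langle\phi_v\rangle_\chi.$$

Here the integral over $Y_g$ is a fixed multiple of $\mathrm{vol}(H_g)^{-1}$ times the $(H,\tilde\chi)$-period of the $g$-translate of a cusp form. This period factors into the local integrals of §4. The archimedean factor does not depend on $\chi$, since $\chi_\infty=1$. It is nonzero by Sun's theorem [Su].

Fix this $\varepsilon$, and put $\Omega^{-1}=C\prod_{v\mid p}c_v$.

Specialize to $k=0$ and $\chi=\chi_\zeta$. For deep $t$, Proposition 3.3(1) gives $\phi_v^0U_t=\lambda_v(t)\,[u(1)t]\Theta_v$. By (8), (FJ) and Proposition 4.1, the element
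$$\mathscr L=\mathrm{Ev}(\otimes_v\phi_v^0,\Phi_0)\in O[[X]][1/p]$$
satisfies (1).

### 5.3 Improved functions

Let $\mathcal R$ be the Henselian local ring of convergent power series in the $k_v$ over $E$, with maximal ideal $\mathfrak m$. Let $M$ be the direct summand of $\mathbf H_c^{i_0}\otimes_\Lambda\mathcal R$ belonging to $(\theta_0,\varepsilon)$. By §5.1, $M/\mathfrak mM$ is the space (7). Put $\mathfrak a=\mathrm{Ann}_{\mathcal R}M$.

**Lemma 5.1.** *The algebra $\mathbb T$ acts on $M$ through a homomorphism $\boldsymbol\theta:\mathbb T\to\mathcal R/\mathfrak a$ lifting $\theta_0$.*

*Proof.* The space (7) is a simple module for the Hecke algebra at the ramified places, and its newvectors form a line. By Nakayama's lemma, the summand of $M$ fixed by the new level is cyclic over $\mathcal R$ and generates $M$ under that Hecke algebra. The algebra $\mathbb T$ acts on this cyclic summand by scalars and commutes with the ramified Hecke algebra. ∎

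Let $\boldsymbol\alpha_v$ be the character of $T(F_v)$ that equals $\kappa_v$ on $T_0$ and satisfies $\boldsymbol\alpha_v(t)=\boldsymbol\theta(U_t)$ for $t\in T^+$. It deforms $\alpha_v$.

Choose a lift $\Phi\in M$ of $\Phi_0$. Let $e\in\{0,+1,-1\}^S$, and set $e_v=0$ for $v\notin S$. Let $R_e$ be the quotient of $\Lambda[[X]]$ by the relations $(1+X_v)(1+X)^{e_v}=1$, for the $v$ with $e_v\neq0$. The symbol $\otimes_v\phi_v^{e_v}$ is defined over $R_e$. Extending scalars, we obtain
$$\mathbf L^e=\mathrm{Ev}(\otimes_v\phi_v^{e_v},\Phi)\in E[[s,k]]\big/(k_v+e_vs:\ e_v\ne0).$$

**Proposition 5.2.** *Put $\mathcal A=\prod_{v\mid p}\mathcal E_v^*\cdot L^{(p)}(\frac12,\pi)/\Omega$.*

1. *We have $\mathbf L^0(s,0)=L_p(\pi,s)$. Also $\mathfrak a\,\mathbf L^e=0$ for every $e$.*
2. *Let $v\in S$ with $e_v=0$, and let $e'$ be obtained by changing $e_v$ to $\epsilon=\pm1$. Then*
$$\mathbf L^e\big|_{k_v=-\epsilon s}=\big(1-\chi(\varpi_v)^{-\epsilon}\boldsymbol\alpha_{v,n}(\varpi_v)^{-1}\big)\,\mathbf L^{e'}.$$
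3. *If $e\in\{\pm1\}^S$, then $\mathbf L^e(0,0)=\mathcal A\prod_{v\in S}e_v$.*

*Proof.* Part (1) follows from §5.2 and $\mathcal R$-linearity. Part (2) follows from (4) and (8), since $\boldsymbol\alpha_v(\tau)/\boldsymbol\alpha_v(\tau')=\boldsymbol\alpha_{v,n}(\varpi_v)$.

For (3), let $v\in S$. Then $\lambda_v$ is trivial on $T_H$. So $\Theta_v(u(y))$ and $\Theta_v(wu(y))$ are invariant under scaling of $y$, and hence constant. Both constants are $1$, because $wu(1)=u(1)\begin{pmatrix}-1&0\\1&1\end{pmatrix}$.

At the origin we therefore have $\phi_v^+=[1]\Theta_v$ and $\phi_v^-=[w]\Theta_v$. Now apply (FJ) and Proposition 4.1, treating the places $v\notin S$ as in §5.2. ∎

## 6. Variation of the eigenvalues

Let $\Sigma$ be either the whole $k$-space or the diagonal line on which all $k_v$ are equal.

**Proposition 6.1.** *Suppose $\mathfrak a$ vanishes on $\Sigma$. Then, on $\Sigma$ and for every $v\in S$,*
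$$\boldsymbol\alpha_{v,n}(\varpi_v)=1+k_v\big(\ell_v(\varpi_v)-\mathcal L_v\big)+O(k^2).$$

*Proof.* **Step 1: classical points.** Restrict $\boldsymbol\theta$ to $\Sigma$. Its image $\mathbb I$ is finite over $\Lambda$. Hence $\mathbb I$ is a compact ring of analytic functions on a small closed polydisc $\mathfrak B\subset\Sigma$ around $0$. Classical points are Zariski dense in $\mathfrak B$.

Some element of $\mathbb T$ kills $\mathbf H_\partial^*$ and has nonzero image under $\theta_0$. Shrink $\mathfrak B$ so that its image in $\mathbb I$ has no zeros.

Let $k\in\mathfrak B$ be classical and nonzero. The specialization $\theta_k$ lies in the support of $\mathbf H_c^{i_0}$ but not in that of $\mathbf H_\partial^*$. By (Con), it occurs in the interior cohomology of weight $\lambda_k$. In regular weight, interior cohomology is cuspidal [LiS]. So $\theta_k$ comes from an ordinary cuspidal representation $\pi_k$, whose characters $\alpha_v$ are the specializations $\boldsymbol\alpha_v(k)$.

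**Step 2: self-duality.** Let $w_0$ be the antidiagonal permutation matrix. The automorphism $g\mapsto w_0\,{}^tg^{-1}w_0$ preserves $K^p$, $I$, $\bar B$ and $\kappa$. (It fixes $z$.) We may take $K_\infty$ to be the standard choice, which it also preserves.

Composing its action with the twist by $\eta\circ\det$ gives a $\Lambda$-linear automorphism of ordinary cohomology. Conjugation by it induces an automorphism of $\mathbb T$, which on spherical eigensystems is $\Pi\mapsto\Pi^\vee\otimes\eta$.

It fixes $\varepsilon$, and it fixes $\theta_0$ by (H2) and (2). So it preserves $M$. Since $\mathbb T$ acts on $M$ by scalars, $\boldsymbol\theta$ is invariant under it. Strong multiplicity one gives $\pi_k\cong\pi_k^\vee\otimes\eta$.

Thus (Gal) provides representations $\rho_k$. By (2) and density, $\boldsymbol\alpha_{v,n}\boldsymbol\alpha_{v,n+1}=1$ for $v\in S$.

The compact ring $\mathbb I$ embeds in $\prod_kO$, where $k$ runs over the classical points of $\mathfrak B$, including $0$. At good Frobenius elements, the tuple $(\mathrm{tr}\,\rho_k)_k$ lies in $\mathbb I$. By Chebotarev, there is a continuous function $\mathcal T:G_F\to\mathbb I$ interpolating all the traces.

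**Step 3: a family of cocycles.** Fix $v\in S$, and put $\boldsymbol\xi_i=\boldsymbol\alpha_{v,i}\,\mathrm{cyc}^{n+1-i}$. By regularity of the Hodge–Tate weights, there is $g_0\in G_{F_v}$ for which the $\xi_i(g_0)$ are distinct. Shrink $\mathfrak B$ so that the differences of the $\boldsymbol\xi_i(g_0)$ are units, and put
$$P_i=\prod_{j\ne i}\frac{g_0-\boldsymbol\xi_j(g_0)}{\boldsymbol\xi_i(g_0)-\boldsymbol\xi_j(g_0)}\in\mathscr O(\mathfrak B)[G_F].$$
Write each $\rho_k$ in an eigenbasis for $g_0$. Then $\rho_k|_{G_{F_v}}$ is upper triangular, and $P_i$ acts as the $i$-th coordinate projector.

Since $\mathbf q_v\ne0$, the entry $\rho_0(g)_{n,n+1}$ is not identically zero. As $\rho_0$ is semisimple, the $n$-th and $(n+1)$-st basis vectors lie in the same irreducible summand. So there is $g_1\in G_F$ with $\rho_0(g_1)_{n+1,n}\ne0$.

For $g\in G_{F_v}$, define
$$b(g)=\boldsymbol\xi_{n+1}(g)^{-1}\,\mathcal T(P_n\,g\,P_{n+1}\,g_1)\in\mathscr O(\mathfrak B).$$
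Its value at a classical point $k$ is
$$\xi_{n+1,k}(g)^{-1}\,\rho_k(g)_{n,n+1}\,\rho_k(g_1)_{n+1,n}.$$
By density, $b$ is a continuous cocycle for the character $\boldsymbol\xi_n/\boldsymbol\xi_{n+1}=\mathrm{cyc}\cdot\boldsymbol\alpha_{v,n}^2$. Its class at $k=0$ is a nonzero multiple of $\mathbf q_v$.

**Step 4: differentiation.** Let $\dot\alpha$ be the linear term of $\boldsymbol\alpha_{v,n}$ at $k=0$. It is a homomorphism from $F_v^\times$ to linear forms on $\Sigma$. Differentiating the cocycle identity shows that $\dot\alpha\cup\mathbf q_v=0$ in $H^2(F_v,E(1))$. By local class field theory, $\dot\alpha(\mathbf q_v)=0$.

On units we have $\dot\alpha=k_v\ell_v$. Since $\mathrm{ord}_v(\mathbf q_v)\neq0$, it follows that $\dot\alpha=k_v(\ell_v-\mathcal L_v\,\mathrm{ord}_v)$. ∎

Recall that $\chi(\varpi_v)=e^{s\ell_v(\varpi_v)}$. So on the locus $k_v=-\epsilon s$ in $\Sigma$, the factor in Proposition 5.2(2) is
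$$\epsilon\,\mathcal L_v\,s+(\text{terms of total degree}\ge2).\tag{9}$$

## 7. Proofs of the main results

### Proof of Theorem A

**Case 1: $\mathfrak a=0$.** Then (9) holds on the whole weight space. Let $m$ be the number of $v\in S$ with $e_v=0$. We prove by induction on $m$ that
$$\mathbf L^e=\mathcal A\prod_{e_v\ne0}e_v\prod_{v\in S,\ e_v=0}\mathcal L_v\cdot s^m+(\text{terms of total degree}>m).\tag{10}$$
For $m=0$, this is Proposition 5.2(3).

Let $m\ge1$. Let $Q$ be the part of degree at most $m$ of the difference between $\mathbf L^e$ and the proposed leading term. Take any $v\in S$ with $e_v=0$, and either sign $\epsilon$. By Proposition 5.2(2), formula (9), the induction hypothesis and $\epsilon^2=1$, the polynomial $Q$ vanishes on the hyperplane $k_v=-\epsilon s$.

So $Q$ is divisible by $2m$ pairwise non-proportional linear forms. Its degree is at most $m<2m$, hence $Q=0$. This proves (10). Taking $e=0$ and $k=0$ gives the theorem.

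**Case 2: $\mathfrak a\ne0$.** Since $E[[s,k]]$ is a domain, Proposition 5.2(1) gives $\mathbf L^0=0$. Thus $L_p(\pi,s)=0$, and we must show that $\mathcal A\prod_{v\in S}\mathcal L_v=0$.

Assume $\mathcal A\ne0$. Restrict $\mathbf L^{(+1,\dots,+1)}$ to the line on which $k_v=-s$ for all $v\mid p$. The restriction has constant term $\mathcal A$ and is killed by $\mathfrak a$. Hence $\mathfrak a$ vanishes on the diagonal line, and Proposition 6.1 applies there.

Applying Proposition 5.2(2) and (9) at each $v\in S$, we get on this line
$$0=\mathbf L^0=\mathcal A\prod_{v\in S}\mathcal L_v\cdot s^r+O(s^{r+1}).$$
So the coefficient vanishes, as required. ∎

### Proof of Corollary B

The curve $A$ has no complex multiplication, since it has a place of multiplicative reduction. By Newton–Thorne [NT], all its symmetric powers are cuspidal automorphic. The representation $\pi=\mathrm{Sym}^{2n-1}\pi_A$ satisfies (H1) with $\lambda=0$, and it satisfies (H3).

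Its partial exterior square $L$-function is
$$\zeta_F(s)\prod_{j=1}^{n-1}L(s,\mathrm{Sym}^{4j}\pi_A),$$
which has a pole at $s=1$. By Jacquet–Shalika [JS], (H2) holds with $\eta=1$.

We have $V=\mathrm{Sym}^{2n-1}(V_pA)(1-n)$. Its character $\xi_{v,n+1}$ is the unramified quotient character of $V_pA$, which is trivial exactly at the split multiplicative places. At such a place, the middle extension has class $n$ times the Kummer class of the Tate period. This identifies $S$ and the $\mathcal L_v$.

For $F=\mathbb Q$ we have $\mu_i=|\cdot|^{n+\frac12-i}$. Therefore
$$\mathcal E_p^*=\frac{\prod_{j=1}^{n-1}(1-p^j)}{\prod_{j=1}^{n}(1-p^{-j})}=\frac{(-1)^{n-1}p^{n(n-1)/2}}{1-p^{-n}}.$$
The factor $(1-p^{-n})^{-1}$ is the Euler factor of $L(\mathrm{Sym}^{2n-1}A,n)$ at $p$, which gives the stated formula. The last assertion follows because $\log_pq_A\neq0$ [BDGP]. ∎
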